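\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\src}{\mathrm{src}}
\newcommand{\fil}{\mathrm{fil}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
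\newcommand{\sD}{\mathsf D}
\newcommand{\sr}{\mathsf r}
\newcommand{\cL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}

\title[Total loss of regularity for SQG]{Instantaneous loss of all Sobolev regularity\\ for the surface quasi-geostrophic equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that solutions of the inviscid surface quasi-geostrophic equation on $\R^2$ can lose all of their Sobolev regularity at once. Given $s<2$ and $T>0$, we find a compactly supported datum, arbitrarily small in $H^s$ and belonging to every supercritical Sobolev space, whose solution is continuous, is smooth away from the origin, and satisfies
\[
\theta(t)\notin H^\sigma(\R^2)\qquad\text{for all }t\in(0,T]\text{ and all }\sigma>0 .
\]
No other weak solution obeying the $L^2$ energy inequality has this datum.
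\end{abstract}

\maketitle

\noindent{\bf MSC(2020):} 35Q35, 35R25

\noindent{\bf Keywords:} Surface quasi-geostrophic equation, loss of regularity, ill-posedness, linked twist map

\section{Introduction}

\subsection{Background}

This paper concerns the inviscid surface quasi-geostrophic (SQG) equation
\begin{equation}\label{eq:SQG}
\partial_t\theta+u[\theta]\cdot\nabla\theta=0,\qquad
u[\theta]=\nabla^\perp\Lambda^{-1}\theta,\qquad \theta(\cdot,0)=\theta_0
\end{equation}
on $\R^2$. Here $\nabla^\perp=(-\partial_2,\partial_1)$, and $\Lambda^{-1}=(-\Delta)^{-1/2}$ is convolution with $G(x)=1/(2\pi|x|)$. The space $W^{s,p}$ scales like the Lipschitz norm when $s=1+2/p$, so the critical $L^2$-based space is $H^2$.

\medskip
\textbf{Subcritical regime.}
For $s>2$ the equation is locally well posed in $H^s$, a theory that goes back to Constantin, Majda and Tabak \cite{CMT}. The endpoint $p=1$ is exceptional: Cozzi, Harrison and Radke \cite{CHR} recently found strong ill-posedness in $W^{k,1}$ for all integers $k\ge3$.

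\medskip
\textbf{Critical regime.}
Elgindi and Masmoudi \cite{EM} obtained mild ill-posedness at the Lipschitz level. Strong ill-posedness in $H^2$ is due to C\'ordoba and Mart\'inez-Zoroa \cite{CM} and to Jeong and Kim \cite{JK}.

\medskip
\textbf{Supercritical regime.}
Every $L^2$ datum has a global weak solution, by a theorem of Resnick \cite{Res}. For $3/2<s<2$, norm inflation and nonexistence in $H^s$ appear in \cite{CM}. In the same range, C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMOsqg} built compactly supported solutions whose Sobolev exponent at time $t$ is $s/(1+\bar ct)$. They had earlier found a jump of the exponent at $t=0$ for the two-dimensional Euler equations \cite{CMOeuler}. Chen, Miao and Xie \cite{CMX} proved such a jump for SQG. For $1<s<2$, their solutions start in $H^s$ and leave $H^\sigma$ for all
\[
\sigma>\sigma_*(s)=\frac{s(3-s)}{1+2s-s^2}.
\]
To our knowledge this is the largest instantaneous loss known for \eqref{eq:SQG}. Those solutions remain in $H^{1+\gamma}$ for some $\gamma>0$, and the gap $s-\sigma_*(s)$ closes as $s\to1$ and as $s\to2$.

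For the linear transport equation, Alberti, Crippa and Mazzucato \cite{ACM} showed that a non-Lipschitz velocity can destroy every positive Sobolev exponent. There the velocity may be chosen freely, which is not so in \eqref{eq:SQG}.

\begin{question}
Does a supercritical Sobolev datum force the solution of \eqref{eq:SQG} to keep any positive amount of regularity?
\end{question}

We show that it does not, however close the datum is to being critical.

\subsection{Main results}

We begin with smooth solutions.

\begin{theorem}\label{thm:inflation}
Let $0\le s<2$, $0<\tau<T$ and $\sigma,\varepsilon,M>0$. Some $\theta_0\in C_c^\infty(\R^2)$ with $\|\theta_0\|_{H^s}\le\varepsilon$ generates a solution of \eqref{eq:SQG} that is smooth on $[0,T]$ and has $\|\theta(t)\|_{H^\sigma}\ge M$ for all $t\in[\tau,T]$.
\end{theorem}

Uniqueness will hold in the following class.

\begin{definition}[Admissible solution]\label{def:adm}
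An admissible solution on $[0,T]$ is a weakly continuous map $\theta:[0,T]\to L^2(\R^2)$ with $\theta(0)=\theta_0$ that solves $\partial_t\theta+\operatorname{div}(\theta u[\theta])=0$ in distributions and satisfies $\|\theta(t)\|_2\le\|\theta_0\|_2$ for all $t$.
\end{definition}

Resnick's solutions are admissible. So are the solutions in $L^\infty_tH^{1+\gamma}$ considered in \cite{CMOsqg,CMX}, since they conserve the $L^2$ norm. We write $\Delta_hf=f(\cdot+h)-f$, and $W^{\sigma,\infty}$ stands for the H\"older space.

\begin{theorem}[Instantaneous total loss of regularity]\label{thm:main}
Let $0\le s<2$ and $T,\varepsilon>0$. There is a compactly supported $\theta_0$ with
\[
\|\theta_0\|_{H^s}\le\varepsilon,\qquad \theta_0\in W^{s',p}(\R^2)\quad\text{whenever }1\le p\le\infty,\ \ 0\le s'<1+\tfrac2p,
\]
and an admissible solution $\theta$ on $[0,T]$ with this datum, such that:
\begin{enumerate}
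\item[(i)] $\theta$ is continuous, vanishes for $|x|\ge1$, and is smooth on $(\R^2\setminus\{0\})\times[0,T]$.
\item[(ii)] For each $t\in(0,T]$ there is a sequence of nonzero vectors $h\to0$ along which
\begin{equation}\label{eq:modulus}
\|\Delta_h\theta(t)\|_1\ge\exp\bigl(-C(\log(1/|h|))^{2/3}\bigr).
\end{equation}
In particular $\theta(t)\notin W^{\sigma,p}(\R^2)$ for all $\sigma>0$ and $1\le p\le\infty$.
\item[(iii)] For each $T'\le T$, $\theta$ is the only admissible solution on $[0,T']$ with datum $\theta_0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Compared with \cite{CMX}, the threshold $\sigma_*(s)>1$ becomes $0$, the restriction $s>1$ disappears, the support is compact, and the uniqueness class is larger. The threshold cannot be lowered, because $\theta(t)\in L^2$, and no $s>2$ is possible. Our argument does not reach the endpoint $s=2$. As in \cite{CMX}, the datum depends on $T$.
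\end{remark}

\begin{remark}
A compactly supported solution satisfying (ii) cannot be $C^1$, so a singular point is unavoidable in (i). Remark~\ref{rem:far} gives a version that is classical everywhere, at the price of an unbounded support.
\end{remark}

\subsection{Ideas of the proof}

A steady shear raises frequencies linearly in time, and this is one source of the finite gap in \cite{CMX}. To reach every $\sigma>0$ we need growth faster than any power of the size of the datum. We construct smooth solutions on $[0,n]$ whose data are polynomial in $n$ and whose frequencies grow like $e^{ct}$.

\smallskip
\noindent{\bf Step 1. A model map.}
We use a linked twist map of the plane \cite{BE,Woj}. It stretches a suitable foliation exponentially and never contracts it, so the leaves form no sharp folds.

\smallskip
\noindent{\bf Step 2. Realization by SQG.}
Distant radial shells produce an angular velocity that takes the same value on two nearby circles. It has strong shear on one circle and is very flat on the other. Weak sources on the flat circle hardly deform, but they act resonantly on the sheared one. There they produce the Hamiltonian $\frac\omega2z_2^2+V(z_1,t)$, with $V$ at our disposal, and this suffices to imitate the model map. The last fact is a quantitative relative of Turaev's approximation theorem \cite{Tur}. Outer shells, the decay of high angular modes across a gap, and coordinates moving with the shear are taken from \cite{CMX}; see also \cite{CM,CMOeuler}. The shells are stabilized by the angular momentum argument of \cite{WP,SV}.

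\smallskip
\noindent{\bf Step 3. The filament.}
In the stirred region we place a scalar of amplitude $e^{-\sqrt n}$. Its gradient becomes exponentially large, so it cannot be treated as a Lipschitz perturbation. We propagate analyticity along its level curves instead. In such norms its own velocity costs only the amplitude times the \emph{logarithm} of the frequency. This step is related to Chemin's striated regularity \cite{Che} and to the almost sharp fronts of Fefferman and Rodrigo \cite{FR}. Here the curves become exponentially long and return close to themselves.

\smallskip
\noindent{\bf Step 4. Inward gluing.}
As in \cite{ACM}, we sum rescaled copies. They are nested around the origin and share a rotational symmetry, so each copy feels the earlier ones essentially as a rigid rotation (compare \cite{EJ}).

\subsection{Notation}

We use polar coordinates $(r,\varphi)$ and put $y=r^2/2-1$. Then $\dd x=\dd y\dd\varphi$, and the flow of $\nabla^\perp\psi$ is $\dot\varphi=\partial_y\psi$, $\dot y=-\partial_\varphi\psi$. The disc of radius $\varrho$ about the origin is $B_\varrho$.

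Three integers are chosen in order: a large odd $k$, then a large $m$, and finally $n$, which tends to infinity. \emph{Symmetric} means invariant, or equivariant, under rotation by $2\pi/m$. The following symbols may change from line to line:
\begin{itemize}
\item $C,c>0$ do not depend on $n$;
\item $A$ is an absolute constant;
\item $P$ is a power of $n$ whose exponent depends only on $k$.
\end{itemize}
We set
\[
\eta=e^{-\sqrt n},\qquad \delta=e^{-n^{1/4}} .
\]
Thus $P\delta^c\to0$, and $P\eta\le\delta^3$ for large $n$.

\subsection{Organization}

Section~\ref{sec:prelim} gathers tools, and Section~\ref{sec:approx} builds the stirring flow. Section~\ref{sec:inflation} controls the exact solution and proves Theorem~\ref{thm:inflation}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:gluing}. The radial shells are computed in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

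\subsection{Basic properties}

We use three known results.
\begin{enumerate}
\item[(K1)] A datum in $C_c^\infty$ has a unique local smooth solution, which continues as long as $\int_0^t\|\nabla\theta\|_\infty$ is finite \cite{CMT}.
\item[(K2)] For the Riesz transforms $\mathcal R=\nabla\Lambda^{-1}$, one has $\|[b,\mathcal R]f\|_2\le C\|b\|_{W^{1,\infty}}\|f\|_{H^{-1}}$ \cite{Cal}.
\item[(K3)] A compactly supported area-preserving diffeomorphism of $\R^2$ is the time-one map of a smooth, compactly supported, time-dependent Hamiltonian. This follows from the theorems of Smale \cite{Sma} and Moser \cite{Mos}.
\end{enumerate}

\subsection{Angular modes}

Let $b_j=4^{-j}\binom{2j}j\in[\frac1{2j+1},1]$ be the Taylor coefficients of $(1-z)^{-1/2}$. Expanding $|1-\varrho e^{\ii\varphi}|^{-1}=(1-\varrho e^{\ii\varphi})^{-1/2}(1-\varrho e^{-\ii\varphi})^{-1/2}$ gives
\begin{equation}\label{eq:modes}
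\Lambda^{-1}\bigl(f(r)e^{\ii\ell\varphi}\bigr)=e^{\ii\ell\varphi}\int G_{|\ell|}(r,r')f(r')r'\dd r',\qquad
G_\ell=\frac1{r_>}\sum_{j\ge0}b_jb_{j+\ell}\Bigl(\frac{r_<}{r_>}\Bigr)^{2j+\ell},
\end{equation}
where $r_<=\min(r,r')$ and $r_>=\max(r,r')$.

\begin{lemma}\label{lem:decay}
Let $f\in L^1$ be symmetric, $|x|\ge1$ and $Q\ge4$. Suppose that $|x'|/|x|\notin(1/Q,Q)$ for all $x'\in\supp f$. Then the nonradial part of $\Lambda^{-1}f$, and its derivatives up to order six, are at most $C_mQ^{-m}\|f\|_1$ at $x$.
\end{lemma}

\begin{proof}
Only modes with $|\ell|\ge m$ contribute. Differentiate \eqref{eq:modes} term by term and sum.
\end{proof}

\subsection{Majorants}

Fix an order $K$. For power series in $\zeta$, we write $\sum f_j\zeta^j\ll\sum\fm_j\zeta^j$ if $|f_j|\le\fm_j$ for $j\le K$. This relation respects sums and products. Suppose $\phi$ is holomorphic and bounded by $M$ on the polydisc of radius $\varrho$ about $z\in\mathbb C^2$. If $E\ll\fm$ and $\fm(0)=0$, Cauchy's estimates give
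\begin{equation}\label{eq:majorant}
\phi(z+E)\ll M(1-2\fm/\varrho)^{-1}.
\end{equation}

\section{Construction of the approximate solution}\label{sec:approx}

\subsection{The model map}

Let $\T^2=\R^2/2\pi\Z^2$, $\mathcal Q=\{0,\pi\}^2$ and $a=10^{-3}$, and put $\Sigma_\beta=\{p\in\T^2:\dist(p,\mathcal Q)>\beta a\}$. Choose a smooth, odd, nondecreasing $f$ with
\[
f(s+\pi)=f(s)+2\pi,\qquad f=0\text{ on }[-a,a],\qquad f'\ge1\text{ on }[2a,\pi-2a].
\]
Define $F=F_2\circ F_1$, where $F_1(p)=(p_1+f(p_2),p_2)$ and $F_2(p)=(p_1,p_2+f(p_1))$. This map preserves area, commutes with $p\mapsto-p$, and is the identity outside $\Sigma_1$. The set
\[
\mathcal C=\{p:\ f'(p_2)\ge1,\ f'(p_1+f(p_2))\ge1\}=-\mathcal C
\]
occupies more than $99\%$ of $\T^2$.

\begin{lemma}\label{lem:cone}
Suppose that $w^0=(1,0)$ and that, for $0\le l<n$,
\begin{equation}\label{eq:pseudo}
p^{l+1}=F(p^l)+O(n^{-4}),\qquad w^{l+1}=DF(p^l)w^l+O(n^{-4}|w^l|).
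\end{equation}
Then $\min\{\dist(p^l,\mathcal Q),a\}$ varies by $O(n^{-3})$. Moreover $|DF(p^l)w^l|\ge(1-Cn^{-3})|w^l|$, and $|DF(p^l)w^l|\ge\frac43|w^l|$ if $p^l\in\mathcal C$.
\end{lemma}

\begin{proof}
The function $\min\{\dist(\cdot,\mathcal Q),a\}$ is Lipschitz and $F$-invariant, which gives the first claim.

Let $\alpha_l$ be the angle between $w^l$ and the closed first quadrant. Each of $DF_1$ and $DF_2$ is a shear with nonnegative entries. It fixes one edge of the quadrant, where its action on directions has derivative one, and it does not move the other edge outward. Hence $\alpha_{l+1}\le\alpha_l+C\alpha_l^2+Cn^{-4}$, and induction gives $\alpha_l\le Cn^{-3}$. For $w$ in the quadrant we have $|DFw|\ge|w|$ everywhere and $|DFw|\ge\sqrt2|w|$ on $\mathcal C$. The remaining claims follow.
\end{proof}

We now move $F$ to the plane. The Weierstrass function $\wp$ of $\T^2$ embeds $\overline{\Sigma_{1/4}}/\pm$ in $\mathbb C$. Choose $c$ so that $\mathcal J=c^2|\wp'|^2$ has mean one on $\Sigma_{1/4}$, and solve $\Delta\psi=1-\mathcal J$ there with Neumann conditions. Following Moser, let $\phi$ be the time-one map of the field $\nabla\psi/(1-t+t\mathcal J)$. Then $\phi$ is odd and $\mathcal J(\phi)\det D\phi=1$. It is real analytic in $\Sigma_{1/4}$, because $\psi$ is.

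Therefore $\iota=c\,\wp\circ\phi$ is an area-preserving embedding of $\overline{\Sigma_{1/4}}/\pm$, analytic in the interior. Define $\widehat F$ by $\widehat F\circ\iota=\iota\circ F$, and extend it by the identity. By (K3), $\widehat F=\widehat F_1$ for the flow $\widehat F_t$ of a Hamiltonian $H(z,t)$. Our convention is $\dot z=X_H=(\partial_2H,-\partial_1H)$. After reparametrizing time, we may take $H$ to be $1$-periodic in $t$. Fix $L$ such that $B_{L/2}$ contains $\supp H$ and the range of $\iota$.

\subsection{Reduction to a shear and a potential}

Let $\omega=2\pi n^4$, and let $O_t$ be the rotation generated by $(\omega z_2,-\omega z_1)$. Note that $O_1=\mathrm{id}$.

\begin{lemma}\label{lem:control}
For large $n$ there is a real trigonometric polynomial
\[
V(z_1,t)=\sum_{0<|j|\le n}\ \sum_{|l|\le n^5}V_{jl}\,e^{\ii(jz_1/L+2\pi lt)},\qquad |V_{jl}|\le Cn^4,
\]
with the following property. If $X$ is within $n^{-4}$ of $X_0=(\omega z_2,-\partial_1V)$ in $C^1(B_L)$ for $0\le t\le1$, then the flow of $X$ is within $Cn^{-4}$ of $O_t\circ\widehat F_t$ in $C^1(B_{L/2})$.
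\end{lemma}

\begin{proof}
Let $e_\tau=(\cos\tau,\sin\tau)$. Fourier inversion in polar coordinates reads
\[
H(z,t)=\frac1{2\pi}\int_0^{2\pi}Q(z\cdot e_\tau,\tau,t)\dd\tau,\qquad
Q(s,\tau,t)=\frac1{2\pi}\operatorname{Re}\int_0^\infty\widehat H(\varrho e_\tau,t)e^{\ii\varrho s}\varrho\dd\varrho ,
\]
and $Q$ is smooth. For $|z_1|\le L$ put $V^0=\frac\omega2z_1^2+Q(z_1,\omega t,t)$. Extend $V^0$ to a $2\pi L$-periodic function of $z_1$ with mean zero, in such a way that $|\partial_{z_1}^i\partial_t^jV^0|\le C_{ij}\omega^{1+j}$. Let $V$ be the indicated partial sum of its Fourier series. Then $V-V^0$ and its first two $z_1$-derivatives are smaller than any negative power of $n$.

Put $z=O_t\tilde z$, so that $z_1=\tilde z\cdot e_{\omega t}$. In the variable $\tilde z$, the field $X$ becomes the Hamiltonian field of $Q(\tilde z\cdot e_{\omega t},\omega t,t)$, up to $O(n^{-4})$ in $C^1$. Write $Q(z\cdot e_\tau,\tau,t)-H(z,t)=\partial_\tau\widetilde Q(z,\tau,t)$, with $\widetilde Q$ periodic in $\tau$. The substitution $\tilde z=z'+\omega^{-1}X_{\widetilde Q}(z',\omega t,t)$ is $O(n^{-4})$-close to the identity, and it turns the field into $X_H+O_{C^1}(n^{-4})$. Apply Gronwall's inequality to the flow and its differential.
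\end{proof}

\subsection{The radial shells and the sources}

The angular velocity we want is
\[
\Omega_1(y)=n^{2k+7}\,y^k\,(y-n^{-1}).
\]
Fix a smooth nonincreasing $\Theta_*(r)$, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Put $R=n^{3k}$ and $\Theta_j=\Theta_*(r/R^j)$. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:shells}
There are real numbers $a_1,\dots,a_{k+1},\Omega_0$ of size at most $P$ such that $\overline\theta_\rad=\sum_ja_jR^j\Theta_j$ satisfies
\[
\bigl\|u[\overline\theta_\rad]-(\Omega_0+\Omega_1)x^\perp\bigr\|_{C^2(B_3)}\le n^{-3k}.
\]
\end{lemma}

In the rest of this section we work in the frame rotating with angular velocity $\Omega_0$. The stirred region is the image of the chart
\[
\Psi_0:B_L\to\R^2,\qquad \varphi=\frac{z_1}{Lm},\quad y=\frac1n+\mu z_2,\qquad \mu=\frac{2\pi}{Lm}\,n^{-k-3}.
\]
The pullback of $\nabla^\perp\psi$ by $\Psi_0$ is the Hamiltonian field of $(Lm/\mu)\,\psi\circ\Psi_0$. For any vector field $v$,
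\begin{equation}\label{eq:pullback}
\|\Psi_0^*v\|_{C^1(B_L)}\le Cn^{k+3}\|v\|_{C^1(\Psi_0(B_L))}.
\end{equation}

On $|y|\le2n^{-2}$ we have $|\Omega_1^{(i)}|\le Cn^{6+2i}$. Since $k$ is odd, $\Omega_1$ takes all values in $[-cn^6,cn^6]$ on $|y|\le n^{-2}/2$. For the indices in Lemma~\ref{lem:control} we may therefore choose $y_{jl}=y_{-j,-l}$ in that interval with
\[
jm\,\Omega_1(y_{jl})=-2\pi l .
\]
Let $\chi_n=n^{30}\chi_0(n^{30}\,\cdot)$, where $\chi_0\ge0$ is a fixed bump function of integral one. Let $r(y)=\sqrt{2+2y}$, and define
\begin{gather*}
\gamma_{jl}=\int G_{|j|m}\bigl(r(1/n),r(y)\bigr)\chi_n(y-y_{jl})\dd y,\\
\overline\theta_\src=\frac{\mu}{Lm}\sum_{j,l}\frac{V_{jl}}{\gamma_{jl}}\,\chi_n(y-y_{jl})\,e^{\ii jm(\varphi-t\Omega_1(y))}.
\end{gather*}
This function is real and symmetric, and it is transported by $\Omega_1x^\perp$. The first term of the series in \eqref{eq:modes} gives $\gamma_{jl}\ge c/n$. Hence
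\begin{equation}\label{eq:src-size}
\|\overline\theta_\src(0)\|_{C^3}\le n^{A-k}.
\end{equation}

\begin{lemma}\label{lem:approx}
If $k$ is large, then $\overline v=\Omega_1x^\perp+u[\overline\theta_\src]$ satisfies $\|\Psi_0^*\overline v-X_0\|_{C^1(B_L)}\le n^{-5}$ for $0\le t\le n$.
\end{lemma}

\begin{proof}
The pullback of $\Omega_1x^\perp$ is $(\omega z_2(1+n\mu z_2)^k,0)$. It differs from $(\omega z_2,0)$ by $O(n^{2-k})$ in $C^1$. By \eqref{eq:modes}, the Hamiltonian of the other term is $\sum V_{jl}e^{\ii(jz_1/L+2\pi lt)}\Gamma_{jl}(z_2,t)$, where
\[
\Gamma_{jl}=\frac1{\gamma_{jl}}\int G_{|j|m}\bigl(r(n^{-1}+\mu z_2),r(y)\bigr)\chi_n(y-y_{jl})\,e^{-\ii jmt(\Omega_1(y)-\Omega_1(y_{jl}))}\dd y .
\]
The phase is $O(n\cdot n\cdot n^8\cdot n^{-30})$ and $G_\ell>0$, so $|\Gamma_{jl}(0,t)-1|\le Cn^{-20}$. The two radii in the kernel are at least $c/n$ apart. Hence the first two $z_2$-derivatives of $\Gamma_{jl}$ are at most $\mu n^A\le n^{A-k}$. Since $\sum j^2|V_{jl}|\le Cn^{12}$, the lemma follows.
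\end{proof}

\subsection{The initial datum}

Let $\Psi=\Psi_0\circ\iota$. This map is even, two-to-one and analytic on $\Sigma_{1/4}$. Its Jacobian has constant modulus $\mathfrak j=\mu/(Lm)$. Choose a smooth, even, $2\pi$-periodic $g$ with $g(s)=0$ if $\dist(s,\pi\Z)\le a$ and $g(s)=\cos s$ if $\dist(s,\pi\Z)\ge2a$. Define
\[
\rho_0(\Psi(p))=\eta\,g(p_2),
\]
and $\rho_0=0$ off the range of $\Psi$. Let $\theta_{\fil,0}$ be the sum of the $m$ rotations of $\rho_0$ by multiples of $2\pi/m$. The datum of a block is
\begin{equation}\label{eq:datum}
\Theta^n=\overline\theta_\rad+\overline\theta_\src(0)+\theta_{\fil,0}.
\end{equation}
It is smooth, symmetric, constant near the origin and supported in $B_P$, and $\|\Theta^n\|_{C^3}\le P$.

\section{Norm inflation in every positive Sobolev space}\label{sec:inflation}

\subsection{A filament in a stirring field}

Let $v$ be a divergence-free field on $\R^2\times[0,n]$, smooth and globally Lipschitz in $x$ and piecewise smooth in $t$. We call $v$ a \emph{stirring field} if at every time:
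\begin{enumerate}
\item[(V1)] $v$ extends holomorphically to the complex $1/P$-neighbourhood of $\Psi_0(B_L)$, with $|v|\le P$ there;
\item[(V2)] $\|\Psi_0^*v-X_0\|_{C^1(B_L)}\le n^{-4}$.
\end{enumerate}

\begin{proposition}\label{prop:filament}
Let $v$ be a stirring field and $T'\le n$. Let $\rho$ be a smooth solution on $[0,T']$ of
\[
\partial_t\rho+(v+u[\rho])\cdot\nabla\rho=0,\qquad\rho(0)=\rho_0 .
\]
Then $\supp\rho(t)\subset\Psi_0(\overline{B_{3L/4}})$ and $\|\nabla\rho(t)\|_\infty\le e^{Cn}$. If $t\ge n^{3/4}$, then
\begin{equation}\label{eq:lower}
\|\Delta_h\rho(t)\|_1\ge e^{-2\sqrt n}\quad\text{for some }h\text{ with }|h|\le e^{-cn^{3/4}}.
\end{equation}
\end{proposition}

We first regularize. For $0<\nu<1$ let $G^\nu=\frac1{2\pi}(|x|^2+\nu^2)^{-1/2}$, the kernel of $e^{-\nu\Lambda}\Lambda^{-1}$, and put $\mathcal K^\nu=\nabla^\perp G^\nu$. With $u[\rho]$ replaced by $\mathcal K^\nu*\rho$, the equation has a solution $\rho^\nu$ on all of $[0,n]$, smooth in $x$. On $[0,T']$,
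\[
\frac{\mathrm d}{\mathrm dt}\|\rho^\nu-\rho\|_2\le\|\nabla\rho\|_\infty\bigl(\|\rho^\nu-\rho\|_2+\|(e^{-\nu\Lambda}-1)\rho\|_2\bigr),
\]
so $\rho^\nu\to\rho$ in $L^2$ as $\nu\to0$. All three conclusions pass to this limit. It therefore suffices to prove them for $\rho^\nu$, uniformly in $\nu$. Until the end of Section~\ref{sec:lower} we write $\rho=\rho^\nu$ and $u_\rho=\mathcal K^\nu*\rho$.

\subsection{Coordinates adapted to the level curves}

Let $\Phi_t$ be the flow of $v+u_\rho$, and let $U=\Sigma_{1/2}$. Identify $\R^2$ with $\mathbb C$ and put
\[
Z(p,t)=\Phi_t(\Psi(p)),\qquad W=\partial_{p_1}Z=J\xi,\qquad J=|W|,\qquad\xi=e^{\ii\vartheta},\qquad\sD=J^{-1}\partial_{p_1}.
\]
Then $\rho(Z,t)=\eta g(p_2)$, and $Z(\cdot,t)$ is a double covering of $Z(U,t)$. On any disc contained in $Z(U,t)$ we may choose an inverse of $Z$ and regard functions of $p$ as functions of $x$. The symbol $\nabla$ always refers to $x$, while $\partial_t$ is taken at fixed $p$. With these conventions,
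\begin{equation}\label{eq:frame}
\sD=\xi\cdot\nabla,\qquad\sD\rho=0,\qquad\nabla p_2=\pm J\xi^\perp/\mathfrak j,\qquad
\xi^\perp\cdot\nabla\vartheta=\operatorname{div}\xi=-\sD\log J .
\end{equation}
The last identity expresses $\operatorname{div}W=0$. Set $\cL=\log W=\log J+\ii\vartheta$. By \eqref{eq:frame}, $|\nabla\xi|\le|\sD\cL|$, so the full gradient of $\xi$ is controlled by derivatives \emph{along} the curves. The evolution is
\begin{equation}\label{eq:L}
\partial_t\cL=B_v+B_\rho,\qquad B_v=\bar\xi\,\sD v,\qquad B_\rho=\bar\xi\,\sD u_\rho,\qquad[\partial_t,\sD]=-\fa\sD,
\end{equation}
where $\fa=\partial_t\log J=\operatorname{Re}(B_v+B_\rho)$. Our first bootstrap assumption is
\begin{equation}\label{eq:B1}
|u_\rho|+|\sD u_\rho|\le\delta\qquad\text{on }\overline U\times[0,t_*].
\end{equation}

\begin{lemma}\label{lem:geometry}
Under \eqref{eq:B1}, the following hold for $t'\le t\le t_*$.
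\begin{enumerate}
\item[(a)] $Z(\overline U,t)\subset\Psi_0(B_{3L/4})$, and $Z(U,t)$ contains the $1/P$-neighbourhood of $\supp\rho(t)$.
\item[(b)] $1/P\le J\le e^{Cn}$ and $J(p,t')\le PJ(p,t)$. Hence $\|\nabla\rho\|_\infty\le\eta e^{Cn}$.
\item[(c)] $J(p,t)\ge e^{ct}/P$ on a subset of $U$ occupying at least $90\%$ of $\T^2$.
\item[(d)] There is a function $\sr(p,t)$, smooth in $p$ and Lipschitz in $t$, with
\[
\delta/P\le\sr\le P\delta,\qquad\fa-\partial_t\log\sr\ge1/n,\qquad|\nabla\sr|\le P\delta(1+|\nabla\xi|).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_{t,l}$ be the flow of $v$ from the integer time $l$ to the time $t\in[l,l+1]$. By Lemma~\ref{lem:control}, $\Psi_0^{-1}S_{t,l}\Psi_0$ is $Cn^{-4}$-close to $O_{t-l}\widehat F_{t-l}$ in $C^1(B_{L/2})$. So $S_{t,l}$ is bi-Lipschitz on $\Psi_0(B_{L/2})$ with constant $P$. By (V1) and variation of constants, the second derivatives of $S_{t,l}^{\pm1}$ are at most $P$.

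For $t\in[l,l+1]$ put $\widetilde Z=S_{t,l}^{-1}(Z)$ and $\widetilde W=\partial_{p_1}\widetilde Z$. Then \eqref{eq:B1} gives
\begin{equation}\label{eq:slow}
|\partial_t\widetilde Z|\le P\delta,\qquad|\partial_t\widetilde W|\le P\delta|\widetilde W|.
\end{equation}
Write $Z(p,l)=\Psi(p^l)$ and $W(p,l)=D\Psi(p^l)w^l$, where $p^0=p$ and the sign of $p^{l+1}$ is chosen to make it close to $F(p^l)$. These sequences obey \eqref{eq:pseudo}. By Lemma~\ref{lem:cone} and induction on $l$, they stay in $\Sigma_{1/3}$, so they are well defined.

The same lemma keeps the labels of $\supp\rho_0$ in $\Sigma_{0.9}$ and the labels in $\partial U$ outside $\Sigma_{0.6}$. Together with \eqref{eq:slow} and the bi-Lipschitz bound, this proves (a). Part (b) follows because $J(p,t)/|w^{\lfloor t\rfloor}|\in[1/P,P]$ and $(1-Cn^{-3})|w^l|\le|w^{l+1}|\le C|w^l|$.

The map $p\mapsto p^l$ is injective and area preserving modulo $\pm$. For each $l$, the labels with $p^l\notin\mathcal C$ thus occupy at most $1\%$ of $\T^2$. By Markov's inequality, all labels in $U$, except at most $2\%$ of $\T^2$, lie in $\mathcal C$ during at least half of the first $\lfloor t\rfloor$ steps. This proves (c).

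For (d), let $|\cdot|_*$ be the flat metric pushed forward by $\Psi$, and set
\[
N^2=(l+1-t)\,|\widetilde W|_*^2+(t-l)\,|DS_{l+1,l}(\widetilde Z)\widetilde W|_*^2,\qquad t\in[l,l+1].
\]
This is continuous across integer times. By \eqref{eq:slow} and Lemma~\ref{lem:cone}, $\partial_t\log N\ge-Cn^{-3}$. Also $N/J$ is the length of $\xi$ in a Riemannian metric which, together with its inverse, has $C^1$ norm at most $P$. Take $\sr=\delta e^{-2t/n}J/N$.
\end{proof}

\subsection{The velocity along the level curves}

Fix an integer $K\ge2$. For a function $f$ on $\overline U$ define
\[
f_j=\frac{\sr^j}{j!}\sD^jf,\qquad[f]=\sum_{j=1}^K\|f_j\|_\infty,\qquad[f]'=\sum_{j=1}^Kj\|f_j\|_\infty .
\]
If $\gamma_x(s)$ denotes the flow of $\xi$ starting at $x$, then $\sum f_j\zeta^j$ is the Taylor series of $f(\gamma_x(\sr\zeta))$. The constants $P$ and $C$ below are independent of $K$ and $\nu$.

\begin{lemma}\label{lem:key}
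Assume \eqref{eq:B1}, and suppose that $[\cL]\le\delta^{3/4}$ at some time $t\le t_*$. Then, at that time,
\begin{equation}\label{eq:key}
\|u_\rho\|_\infty+[u_\rho]\le P\eta,\qquad[u_\rho]'\le P\eta\,(1+[\cL]'),\qquad[B_\rho]'\le C_\nu(1+[\cL]'),
\end{equation}
where $C_\nu$ does not depend on $K$.
\end{lemma}

\begin{proof}
Put
\[
\fl=\sum_{j=1}^K\|\cL_j\|_\infty\zeta^j,\qquad\fm=4(e^{2\fl}-1)+\delta^{1/2}\zeta e^{\fl}.
\]
Then $\fm(1)\le C\delta^{1/2}$ and $\fm'(1)\le C(1+[\cL]')$. We claim that at every $x\in Z(\overline U,t)$,
\begin{equation}\label{eq:claim}
u_\rho(\gamma_x(\sr\zeta))\ll\frac{Cn\eta}{1-C\fm},\qquad\nabla u_\rho(\gamma_x(\sr\zeta))\ll\frac{C_\nu}{1-C\fm}.
\end{equation}
The majorants do not depend on $x$. Evaluating them and their derivatives at $\zeta=1$ gives \eqref{eq:key}; for the last bound use $B_\rho=\bar\xi\,(\nabla u_\rho\,\xi)$ and $\xi(\gamma_x(\sr\zeta))\ll e^{\fl}$.

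To prove the claim, note that for real $z\ne0$ the function $z'\mapsto\mathcal K^\nu(z+z')$ is holomorphic in $|z'|\le c|z|$. It is bounded there by $C|z|^{-2}$, and its gradient is bounded by $C\nu^{-3}$. Also
\begin{equation}\label{eq:shift}
\gamma_x(\sr\zeta)-x\ll P\delta\,\zeta e^{\fl}.
\end{equation}
Let $\varrho$ be one third of the width $1/P$ in Lemma~\ref{lem:geometry}(a). If $\dist(x,\supp\rho)\ge\varrho$, then \eqref{eq:majorant} and \eqref{eq:shift} give \eqref{eq:claim} directly.

Otherwise the disc $B(x,2\varrho)$ lies in $Z(U,t)$. Choose $\chi\in C_c^\infty(B(x,\varrho))$ with $0\le\chi\le1$, $\chi(x)=1$ and $|\nabla\chi|\le P$. For small real $\zeta$ define
\[
Y(x')=\gamma_{x'}\bigl(\zeta\,\sr(x')\chi(x')\bigr),
\]
with $Y(x')=x'$ off $B(x,\varrho)$. This is a diffeomorphism of $\R^2$, and $\rho\circ Y=\rho$.

We compute $DY$. Let $q(s)=\log J(\gamma_{x'}(s))-\log J(x')$. By \eqref{eq:frame}, a solution $\alpha\xi^\perp+\beta\xi$ of the linearized equation along $\gamma_{x'}$ has $\alpha'=-q'\alpha$ and $\beta'=\alpha\,\sD\vartheta$. Therefore
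\[
(\xi\cdot\nabla_{x'})\gamma=\xi(\gamma),\qquad
(\xi^\perp\cdot\nabla_{x'})\gamma=e^{-q}\xi^\perp(\gamma)+\Bigl(\int_0^se^{-q}\dd\vartheta\Bigr)\xi(\gamma).
\]
At $s=\zeta\sr\chi$, the increments of $\log J$ and of $\vartheta$ are majorized by $\fl$, and the integral is majorized by $e^{\fl}-1$. The remaining term in $DY$ is $\zeta\,\xi(\gamma)\otimes\nabla(\sr\chi)$. Since $|\nabla\xi|\le[\cL]/\sr\le P\delta^{-1/4}$, Lemma~\ref{lem:geometry}(d) gives $|\nabla(\sr\chi)|\le\delta^{1/2}$. Hence
\[
DY-I\ll\fm,\qquad Y(x)-Y(x')-(x-x')\ll|x-x'|\,\fm ,
\]
and \eqref{eq:majorant} yields
\[
\mathcal K^\nu(Y(x)-Y(x'))\det DY(x')\ll C|x-x'|^{-2}(1-C\fm)^{-1}.
\]

Let $D=B(x,1)$, which $Y$ maps onto itself. Changing variables by $Y$ gives
\begin{align*}
u_\rho(Y(x))={}&\int\mathcal K^\nu(Y(x)-Y(x'))\bigl(\rho(x')-\rho(x)1_D(x')\bigr)\det DY(x')\dd x'\\
&+\rho(x)\int_D\mathcal K^\nu(Y(x)-x')\dd x'.
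\end{align*}
The last integral is an integral of $G^\nu$ over $\partial D$, so it is majorized by $C(1-C\fm)^{-1}$. For the first one, Lemma~\ref{lem:geometry}(b) gives
\[
\int\frac{|\rho(x')-\rho(x)1_D(x')|}{|x-x'|^2}\dd x'\le C\eta\log\Bigl(2+\frac{\|\nabla\rho\|_\infty}\eta\Bigr)\le Cn\eta .
\]
Since $\nu>0$, the integrands are smooth and can be expanded in $\zeta$ under the integral sign. This proves the first half of \eqref{eq:claim}. The second follows from the same change of variables applied to $\nabla\mathcal K^\nu*\rho$, with no subtraction.
\end{proof}

\subsection{Bootstrap closure for the filament}

Choose $K\ge C_\nu/\eta$, and set
\[
\mathcal N(t)=\sum_{j=1}^K\Bigl(\sup_{t'\le t}\|\cL_j(t')\|_\infty+\frac jn\int_0^t\|\cL_j\|_\infty\dd t'\Bigr).
\]
Because $\Psi$ is analytic and $J\ge1/P$, at time zero we have $|\sD^j\cL|\le P^jj!$ for $j\ge1$. Hence $\mathcal N(0)\le P\delta$. Lemma~\ref{lem:geometry} does not need \eqref{eq:B1} when $t_*=0$, so Lemma~\ref{lem:key} shows that \eqref{eq:B1} holds strictly at $t=0$. Assume now \eqref{eq:B1} and $\mathcal N(t_*)\le\delta^{3/4}$. We improve both bounds.

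From \eqref{eq:L} we get $[\partial_t,\sD^j]=-\sum_{i<j}\binom j{i+1}(\sD^i\fa)\sD^{j-i}$. Therefore
\begin{equation}\label{eq:Lj}
\partial_t\cL_j+j\lambda_*\cL_j=(B_v)_j+(B_\rho)_j-\sum_{i=1}^{j-1}\frac{j-i}{i+1}\,\fa_i\cL_{j-i},\qquad
\lambda_*=\fa-\partial_t\log\sr\ge\frac1n .
\end{equation}

\emph{The external field.} In complex notation $B_v=\partial v(Z)+\bar\partial v(Z)e^{-2\ii\vartheta}$, and $\partial v$ is purely imaginary. Put $\beta=\bar\partial v(Z)e^{-2\ii\vartheta}$, so that $\operatorname{Re}\beta=\fa+O(\delta)$ and $|\beta|\le P$. By (V1), \eqref{eq:majorant} and \eqref{eq:shift},
\begin{equation}\label{eq:Bv}
\sum_{j=1}^K\|(B_v)_j+2\ii\beta\vartheta_j\|_\infty\le P(\delta+[\cL]^2)\le P\delta .
\end{equation}

\emph{The self-induced field.} We have $(B_\rho)_j=\sr^{-1}\sum_{i\le j}(i+1)\,\bar\xi_{j-i}\,(u_\rho)_{i+1}$. For $j<K$ we use the first two bounds in \eqref{eq:key}. For $j=K$ we use the third, through $\|(B_\rho)_K\|_\infty\le[B_\rho]'/K$. This gives
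\begin{equation}\label{eq:Brho}
\sum_{j=0}^{K-1}\frac{\|(B_\rho)_j\|_\infty}{j+1}\le\frac{P\eta}\delta,\qquad
[B_\rho]\le\frac{P\eta}\delta\,(1+[\cL]').
\end{equation}
The first inequality and \eqref{eq:key} improve \eqref{eq:B1} to $|u_\rho|+|\sD u_\rho|\le\delta^2$.

\emph{The commutator.} By \eqref{eq:Bv} and \eqref{eq:Brho}, $\sum_{i=1}^{K-1}\|\fa_i\|_\infty/(i+1)\le P\delta^{3/4}$. The last terms in \eqref{eq:Lj}, summed over $j$, are therefore at most $P\delta^{3/4}[\cL]'$.

Since $\int_0^{t_*}[\cL]'\le n\delta^{3/4}$, the imaginary and real parts of \eqref{eq:Lj} take the form
\[
\partial_t\vartheta_j+(j\lambda_*+2\fa)\vartheta_j=\mathcal E_j,\qquad
\partial_t(\log J)_j+j\lambda_*(\log J)_j=2(\operatorname{Im}\beta)\vartheta_j+\mathcal E_j',
\]
with
\[
\sum_j\int_0^{t_*}\bigl(\|\mathcal E_j\|_\infty+\|\mathcal E_j'\|_\infty\bigr)\dd t\le P\delta .
\]
By Lemma~\ref{lem:geometry}(b), the propagator of the first equation from $t'$ to $t$ is at most
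\[
e^{-j(t-t')/n}\bigl(J(t')/J(t)\bigr)^2\le Pe^{-j(t-t')/n}.
\]
That of the second is at most $e^{-j(t-t')/n}$. Apply Duhamel's formula first to $\vartheta_j$ and then to $(\log J)_j$, and sum over $j$. The result is $\mathcal N(t_*)\le P\delta$.

By continuity, \eqref{eq:B1} and Lemma~\ref{lem:geometry} hold on all of $[0,n]$. Moreover
\begin{equation}\label{eq:Lipxi}
|\nabla\xi|\le[\cL]/\sr\le P .
\end{equation}
This proves the first two assertions of Proposition~\ref{prop:filament}.

\subsection{The lower bound}\label{sec:lower}

Fix $t\ge n^{3/4}$. Call $p\in U$ \emph{good} if $\dist(p_2,\pi\Z)\ge3a$ and $J(p,t)\ge e^{ct}/P$. By Lemma~\ref{lem:geometry}(c), good labels fill at least half of $\T^2$.

Let $x=Z(p,t)$ with $p$ good, and choose a coordinate vector $\mathbf e$ with $|\mathbf e\cdot\xi^\perp(x)|\ge2^{-1/2}$. By \eqref{eq:frame}, \eqref{eq:Lipxi} and $J\ge1/P$, the increment $|p_2(x+s\mathbf e)-p_2(x)|$ increases with $s$ and reaches $\delta$ at some $s_*\le P\delta$. We claim that
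\begin{equation}\label{eq:distortion}
\tfrac12\le J(x+s\mathbf e,t)/J(x,t)\le2\qquad\text{for }0\le s\le s_* .
\end{equation}

Follow the particles at $x$ and $x+s\mathbf e$ backward in time, and let $\mathbf d(t')$ be their difference. Evaluate $\xi$ and $\fa$ at the first particle. As long as $|\mathbf d|\le\delta^{3/4}$, both particles lie in a disc contained in $Z(U,t')$, and their values of $p_2$ differ by at most $\delta$. By \eqref{eq:Lipxi}, the level curves of $p_2$ have curvature at most $P$. The derivative of $p_2$ in the direction $\xi^\perp$ has size at least $1/P$ throughout the disc. Hence
\[
|\mathbf d\cdot\xi^\perp|\le P(\delta+|\mathbf d|^2)\le P\delta .
\]
By \eqref{eq:B1}, $\dot{\mathbf d}=\nabla v\,\mathbf d+O(P\delta)$, and $|\partial_t\xi|\le P$. So
\[
\frac{\mathrm d}{\mathrm dt'}(\mathbf d\cdot\xi)=\fa\,\mathbf d\cdot\xi+O(P\delta).
\]
The backward propagator of this equation is a ratio $J(t')/J(t'')$ with $t'\le t''$, which is at most $P$. Thus $|\mathbf d|\le P\delta$, and by continuity this holds on all of $[0,t]$.

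Now $\fa=\xi\cdot\nabla v\,\xi+O(\delta)$. The values of $\fa$ at the two particles therefore differ by at most $P\delta$, and so do the initial values of $\log J$. Integrating $\partial_t\log J=\fa$ proves \eqref{eq:distortion}.

Let $2^q\le J(p,t)<2^{q+1}$ and $h=\mathfrak j\delta2^{-q-2}\mathbf e$. By \eqref{eq:frame} and \eqref{eq:distortion}, $|h|\le s_*$, and $p_2$ changes by an amount between $\delta/16$ and $\delta$ from $x$ to $x+h$. Since $|g'|\ge\sin2a$ on this range, $|\Delta_h\rho(x,t)|\ge c\eta\delta$.

There are only $O(n)$ possible pairs $(q,\mathbf e)$. One of them occurs on a set of points $x$ of area at least $c\,\mathfrak j/n$. For the corresponding $h$ we have $|h|\le Pe^{-ct}$ and $\|\Delta_h\rho(t)\|_1\ge\eta\delta/P$. This gives \eqref{eq:lower} and completes the proof of Proposition~\ref{prop:filament}.\qed

\subsection{The exact solution}

We allow a small external field, which will be needed for gluing.

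\begin{proposition}\label{prop:block}
There are $k$ and $m\ge3$ such that the following holds for large $n$ and $T'\le n$. Let $e$ be a smooth, symmetric, divergence-free and globally Lipschitz field. Suppose that it extends holomorphically to the complex $1$-neighbourhood of $B_{4R^{k+1}}$, with $|e|\le\eta$ there. Let $\theta$ be a smooth symmetric solution on $[0,T']$ of
\[
\partial_t\theta+(u[\theta]+e)\cdot\nabla\theta=0,\qquad\theta(0)=\Theta^n .
\]
Then $\supp\theta(t)\subset B_{3R^{k+1}}$, $\|\nabla\theta(t)\|_\infty\le e^{Cn}$, and $\theta(t)$ satisfies \eqref{eq:lower} for $t\ge n^{3/4}$.
\end{proposition}

\begin{proof}
Let $\theta_j$, $\theta_\src$, $\theta_\fil$ and $\rho$ be the transports of $\Theta_j$, $\overline\theta_\src(0)$, $\theta_{\fil,0}$ and $\rho_0$ by the full velocity. Put
\[
\theta_\err=\sum_ja_jR^j(\theta_j-\Theta_j),\qquad\mathcal A_j=\{R^j/2\le r\le3R^j\}.
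\]
We assume on an initial time interval that
\begin{equation}\label{eq:B2}
\supp(\theta_j-\Theta_j)\subset\mathcal A_j,\quad\|\theta_\err\|_{H^4}\le1,\quad
\supp\theta_\src\subset\{|y|\le n^{-2}\},\quad\supp\rho\subset\Psi_0(B_L),
\end{equation}
the last inclusion being understood in the rotating frame. We improve each condition. The exponent $k$ is fixed by Steps 2 and 3, which involve only the absolute constant $A$. Then $m$ is fixed by Step 1.

\smallskip
\noindent\emph{Step 1. The shells.}
Let $u'$ be the full velocity minus $u[a_jR^j\theta_j]$. By Lemma~\ref{lem:decay} with $Q=R/6$, we have $|x\cdot u'|\le Pn^{-m}$ on $\mathcal A_j$. A scalar exerts no torque on itself, since $\int f\,\partial_\varphi\Lambda^{-1}f=0$. Also $\int x\cdot u'\,\Theta_j=0$, since $x\Theta_j$ is a gradient. Hence
\[
\Bigl|\frac{\mathrm d}{\mathrm dt}\int r^2\theta_j\Bigr|=2\Bigl|\int x\cdot u'\,(\theta_j-\Theta_j)\Bigr|\le Pn^{-m}.
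\]
If a set $E$ has the same area as $B_\varrho$, then
\[
\int_Er^2-\int_{B_\varrho}r^2=\int_{E\triangle B_\varrho}|r^2-\varrho^2|\ge\frac{|E\triangle B_\varrho|^2}{4\pi}.
\]
Apply this to the superlevel sets of $\theta_j$ and integrate over the levels in $(0,1)$. We obtain $\|\theta_j-\Theta_j\|_1^2\le4\pi\int r^2(\theta_j-\Theta_j)\le Pn^{-m}$. Interpolation with $|\theta_j-\Theta_j|\le1$ and with \eqref{eq:B2} gives
\begin{equation}\label{eq:H3}
\|\theta_\err\|_2\le Pn^{-m/4},\qquad\|\theta_\err\|_{H^3}\le Pn^{-m/16}.
\end{equation}

On $\bigcup\mathcal A_j$, write the full velocity as $\Omega^\sharp(r,t)x^\perp+u[\theta_\err]+e^\sharp$. Here $e^\sharp$ consists of $e$ and the velocity of the nonradial part of $\theta_\src+\theta_\fil$. We have $\|\Omega^\sharp\|_{C^5}\le P$ and, by Lemma~\ref{lem:decay}, $\|e^\sharp\|_{C^5}\le Pn^{-m}$. The equation for the error is
\[
\bigl(\partial_t+\Omega^\sharp\partial_\varphi+(u[\theta_\err]+e^\sharp)\cdot\nabla\bigr)\theta_\err
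=\frac{\partial_r\overline\theta_\rad}r\,\partial_\varphi\Lambda^{-1}\theta_\err-e^\sharp\cdot\nabla\overline\theta_\rad .
\]
Apply $\mathcal D_i=\partial_\varphi^{4-i}(r\partial_r)^i$, $0\le i\le4$, and pair with $f=\mathcal D_i\theta_\err$. The terms are estimated as follows.
\begin{itemize}
\item The only fourth-order term in the commutator with $\Omega^\sharp\partial_\varphi$ is $i\,r\partial_r\Omega^\sharp\,\mathcal D_{i-1}\theta_\err$.
\item The commutator with $u[\theta_\err]\cdot\nabla$ is at most $P\|\theta_\err\|_{H^3}\|\theta_\err\|_{H^4}$ in $L^2$. The terms containing $e^\sharp$ are at most $Pn^{-m}$.
\item The operator $\partial_\varphi\Lambda^{-1}$ commutes with $\partial_\varphi$, and its commutator with $r\partial_r$ is itself. So the only fourth-order term on the right is $\nabla^\perp\overline\theta_\rad\cdot\mathcal Rf$. As $\mathcal R$ is skew-adjoint, (K2) bounds its pairing with $f$ by $P\|f\|_{H^{-1}}\|f\|_2\le P\|\theta_\err\|_{H^3}\|f\|_2$.
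\end{itemize}
All other terms are at most $P\|\theta_\err\|_{H^3}$ in $L^2$. By \eqref{eq:H3},
\[
\frac{\mathrm d}{\mathrm dt}\|\mathcal D_i\theta_\err\|_2\le P\bigl(i\|\mathcal D_{i-1}\theta_\err\|_2+n^{-m/16}\bigr).
\]
Induction on $i$ gives $\|\theta_\err\|_{H^4}\le Pn^{-m/16}$. The radial speed on $\mathcal A_j$ obeys the same bound. The exponent in $P$ does not depend on $m$, so we can fix $m$ such that both quantities are at most $n^{-3k}$. This improves the first two conditions in \eqref{eq:B2}.

\smallskip
\noindent\emph{Step 2. The sources.}
Pass to the rotating frame. By Step 1 and Lemma~\ref{lem:shells}, the velocity on $B_3$ is
\[
\Omega_1x^\perp+u[\theta_\src]+u[\theta_\fil]+e',\qquad\|e'\|_{C^2(B_3)}\le Cn^{-3k}.
\]
On $|y|\le2n^{-2}$, the term $u[\theta_\fil]$ is at most $P\eta$ in $C^2$. Cut $\Omega_1$ off smoothly in $n^{-2}\le|y|\le2n^{-2}$, and let $\mathcal S_t$ be the flow of the resulting shear. For $t\le n$, the first three derivatives of $\mathcal S_t^{\pm1}$ are at most $n^A$.

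The function $\widetilde\theta=\theta_\src\circ\mathcal S_t$ is transported by the pullback of $u[\theta_\src]+u[\theta_\fil]+e'$, which we may cut off in the same way. By the H\"older estimate for the Riesz transforms, this field has $C^{1,1/2}$ norm at most
\[
n^A\bigl(\|\widetilde\theta\|_{C^{1,1/2}}+n^{-2k}\bigr).
\]
For large $k$, the transport estimate in $C^{1,1/2}$ and \eqref{eq:src-size} then give $\|\widetilde\theta\|_{C^{1,1/2}}\le n^{A-k}$ up to time $n$. The support of $\widetilde\theta$ therefore moves by at most $n^{A-k}$, which improves the third condition in \eqref{eq:B2}. We also obtain
\begin{equation}\label{eq:src-error}
\|\theta_\src-\overline\theta_\src\|_\infty=\|\widetilde\theta(t)-\widetilde\theta(0)\|_\infty\le n^{A-2k}.
\end{equation}

\smallskip
\noindent\emph{Step 3. The filament.}
Let $v$ be the velocity in the rotating frame minus $u[\rho]$. The function $\theta-\rho$ is constant on the $c/n$-neighbourhood of $\Psi_0(B_L)$, which gives (V1). By \eqref{eq:src-error},
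\[
v-\overline v=u[\theta_\src-\overline\theta_\src]+u[\theta_\fil-\rho]+e'
\]
is at most $n^{A-2k}$ in $C^1(\Psi_0(B_L))$. For large $k$, Lemma~\ref{lem:approx} and \eqref{eq:pullback} give (V2). After the bootstrap interval, continue $v$ by $\overline v$, with $\Omega_1$ cut off outside $B_3$. Then $v$ is a stirring field, and Proposition~\ref{prop:filament} improves the last condition in \eqref{eq:B2}.

Thus \eqref{eq:B2} holds on $[0,T']$, and the support and gradient bounds follow. For $|h|\le e^{-cn^{3/4}}$ we have $\Delta_h\theta=\Delta_h\rho$ on the support of $\Delta_h\rho$. So $\theta$ inherits \eqref{eq:lower}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inflation}}

Set
\[
\lambda=e^{2\sqrt n},\qquad\kappa=n/T,\qquad\vartheta^n(x)=\kappa\lambda^{-1}\Theta^n(\lambda x).
\]
Scaling and interpolation give
\begin{equation}\label{eq:small}
\|\vartheta^n\|_{W^{s',p}}\le P\lambda^{s'-1-2/p}\qquad(0\le s'\le3,\ 1\le p\le\infty).
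\end{equation}
In particular $\|\vartheta^n\|_{H^s}\to0$. By Proposition~\ref{prop:block} with $e=0$ and by (K1), the solution $\Theta$ with datum $\Theta^n$ is smooth on $[0,n]$. Hence $\theta(x,t)=\kappa\lambda^{-1}\Theta(\lambda x,\kappa t)$ solves \eqref{eq:SQG} on $[0,T]$ with datum $\vartheta^n$, and it is supported in $B_1$. For each $t\in[n^{-1/4}T,T]$,
\begin{equation}\label{eq:lower2}
\|\Delta_h\theta(t)\|_1\ge e^{-8\sqrt n}\quad\text{for some }h\text{ with }|h|\le e^{-cn^{3/4}}.
\end{equation}
For functions supported in $\overline{B_1}$, and for $|h|\le1$ and $0<\sigma<1$,
\begin{equation}\label{eq:embed}
\|\Delta_hf\|_1\le C|h|^\sigma\|f\|_{W^{\sigma,p}} .
\end{equation}
We may assume $\sigma<1$. Then $\|\theta(t)\|_{H^\sigma}\ge c\exp(c\sigma n^{3/4}-8\sqrt n)$ on $[n^{-1/4}T,T]$, and it remains to take $n$ large.\qed

\section{Gluing and instantaneous loss}\label{sec:gluing}

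\subsection{Inserting a block}

Call a solution of \eqref{eq:SQG} on $[0,T]$ \emph{regular} if it is smooth, symmetric and compactly supported in $B_1$, and its datum is constant near the origin.

\begin{lemma}\label{lem:insert}
Let $\theta^\circ$ be regular. For large $n$, the solution $\theta$ with datum $\theta^\circ(0)+\vartheta^n$ is regular and satisfies \eqref{eq:lower2}. As $n\to\infty$, $\theta\to\theta^\circ$ uniformly on $\R^2\times[0,T]$, and all spatial derivatives converge uniformly on $\{|x|\ge\varrho'\}\times[0,T]$ for each $\varrho'>0$.
\end{lemma}

\begin{proof}
By symmetry, the flow of $\theta^\circ$ fixes the origin. So there is $\varrho>0$ such that $\nabla\theta^\circ(t)=0$ on $B_{4\varrho}$ for all $t\le T$. The solution $\theta$ is symmetric by uniqueness. Write $\theta=\theta_\out+\theta_\inn$, where the two terms are the transports of $\theta^\circ(0)$ and $\vartheta^n$. Assume on an initial interval that
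\[
\supp\theta_\inn\subset B_{\varrho/2},\qquad\supp\nabla\theta_\out\subset B_1\setminus B_{2\varrho},\qquad\|\theta_\out-\theta^\circ\|_{H^4}\le1 .
\]

In the equation for $\theta_\out$ we may cut off the stream function $\Lambda^{-1}\theta_\inn$ inside $B_{2\varrho}$, away from $\supp\theta_\inn$. All derivatives of the resulting velocity are $O(\|\vartheta^n\|_1)$, which tends to zero. The standard energy estimates, whose constants depend only on $\theta^\circ$, show that $\theta_\out\to\theta^\circ$ in every $H^j$, uniformly in time. The corresponding flows converge uniformly as well. This improves the last two assumptions.

The field $u[\theta_\out]=G*\nabla^\perp\theta_\out$ is holomorphic and bounded on a fixed complex ball about the origin. It is symmetric with $m\ge3$, and divergence free. Hence it equals $\varpi(t)x^\perp+O(|x|^2)$ on that ball. Rescale $\theta_\inn$ as in the proof of Theorem~\ref{thm:inflation}, and pass to the frame that removes the rotation $\varpi(t)x^\perp$. We obtain the equation of Proposition~\ref{prop:block}, with $|e|\le P/\lambda\le\eta$ on the required neighbourhood. That proposition confines $\theta_\inn$ to $B_{P/\lambda}$, which improves the first assumption. It also bounds $\|\nabla\theta_\inn\|_\infty$.

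By (K1), $\theta$ is smooth on $[0,T]$. Since $\theta_\out$ is constant on $B_{2\varrho}$, the bound \eqref{eq:lower2} passes from $\theta_\inn$ to $\theta$. The convergence follows from $\|\theta_\inn\|_\infty\le P/\lambda$ and the bound on its support.
\end{proof}

\subsection{Gluing of blocks and convergence}

Start from $\theta^{(0)}=0$. Apply Lemma~\ref{lem:insert} repeatedly, with $n_1<n_2<\cdots$, to obtain regular solutions $\theta^{(J)}$ with data $\sum_{I\le J}\vartheta^{n_I}$. Put $M_J=\sup_{t\le T}\|\nabla\theta^{(J)}(t)\|_\infty$. We take each $n_J$ so large that $\|\vartheta^{n_J}\|_{H^s}\le2^{-J}\varepsilon$ and, for all $1\le I<J$ and $t\le T$,
\begin{gather}
\|\theta^{(J)}-\theta^{(J-1)}\|_\infty\le2^{-J-4}e^{-8\sqrt{n_I}},\qquad
\|\theta^{(J)}-\theta^{(J-1)}\|_{C^J(\{|x|\ge1/J\})}\le2^{-J},\label{eq:choice1}\\
\|\vartheta^{n_J}\|_2\le2^{-J}e^{-TM_I}.\label{eq:choice2}
\end{gather}

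Let $\theta_0=\sum_J\vartheta^{n_J}$. Then $\|\theta_0\|_{H^s}\le\varepsilon$. By \eqref{eq:small}, the series converges in $W^{s',p}$ whenever $0\le s'<1+2/p$.

By \eqref{eq:choice1}, $\theta^{(J)}$ converges uniformly, and hence in $C([0,T];L^2)$, to a continuous function $\theta$ that vanishes for $|x|\ge1$. The limit solves \eqref{eq:SQG} in distributions and conserves the $L^2$ norm, so it is admissible. Its spatial derivatives are continuous away from the origin, and therefore so are those of $u[\theta]$. Smoothness in time then follows from the equation. This proves Theorem~\ref{thm:main}(i).

\subsection{Instantaneous loss and uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:main}\textup{(ii)} and \textup{(iii)}]
\emph{Loss of regularity.} Fix $t\in(0,T]$, and let $J$ be so large that $n_J^{-1/4}T\le t$. By \eqref{eq:choice1}, $\|\theta(t)-\theta^{(J)}(t)\|_1\le\frac14e^{-8\sqrt{n_J}}$. So \eqref{eq:lower2} provides $h_J$ with
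\[
0<|h_J|\le e^{-cn_J^{3/4}},\qquad\|\Delta_{h_J}\theta(t)\|_1\ge\tfrac12e^{-8\sqrt{n_J}} .
\]
This is \eqref{eq:modulus}. It is incompatible with \eqref{eq:embed} for every $\sigma\in(0,1)$ and every $p$. Larger $\sigma$ are excluded by embedding.

\emph{Uniqueness.} Let $\widetilde\theta$ be an admissible solution on $[0,T']$ with datum $\theta_0$, and put $w=\widetilde\theta-\theta^{(J)}$. Test the equation for $\widetilde\theta$ with the smooth, compactly supported function $\theta^{(J)}$. Since $\int\theta^{(J)}u[w]\cdot\nabla\theta^{(J)}=0$, we get
\[
\int\widetilde\theta\,\theta^{(J)}\dd x\,\Big|_0^t=\int_0^t\!\!\int w\,u[w]\cdot\nabla\theta^{(J)}\dd x\dd t' .
\]
Combine this with the energy inequality for $\widetilde\theta$ and the conservation of $\|\theta^{(J)}\|_2$. The result is
\[
\|w(t)\|_2^2\le\|w(0)\|_2^2+2M_J\int_0^t\|w\|_2^2\dd t' .
\]
By Gronwall's inequality and \eqref{eq:choice2},
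\[
\|w(t)\|_2\le e^{TM_J}\sum_{I>J}\|\vartheta^{n_I}\|_2\le2^{-J}.
\]
Letting $J\to\infty$ gives $\widetilde\theta=\theta$.
\end{proof}

\begin{remark}\label{rem:far}
The solutions in Theorem~\ref{thm:inflation} can also be translated far apart, as in \cite[Section~5]{CMX}. The decoupling lemma proved there says that two smooth compactly supported solutions, once sufficiently separated, superpose on $[0,T]$ up to an arbitrarily small error in $H^4$. Using it in place of Lemma~\ref{lem:insert} gives a limit in $C([0,T];H^4_{\mathrm{loc}})$, which is a classical solution at every point. The proofs of (ii) and (iii) still apply, with \eqref{eq:lower2} and \eqref{eq:embed} used on a disc of fixed radius around each block.
\end{remark}

\appendix
\section{Radial shell formulas}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:shells}]
Write $u[\Theta_*]=\Omega_*(r)x^\perp$. Applying \eqref{eq:modes} with $\ell=1$ to $\nabla\Theta_*$ gives, for $r<1$,
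\[
\Omega_*(r)=\sum_{l\ge0}\beta_lr^{2l},\qquad\beta_l=b_lb_{l+1}\int_1^2\varrho^{-2l-1}\Theta_*'(\varrho)\dd\varrho\in[-1,0).
\]
Put $x_j=R^{-2j}$. By scaling, the angular velocity of $\sum_ja_jR^j\Theta_j$ on $B_R$ is
\[
\sum_{l\ge0}\beta_l\,\mathsf M_l\,r^{2l},\qquad\mathsf M_l=\sum_{j=1}^{k+1}a_jx_j^l .
\]

The function $\Omega_1$ is a polynomial of degree $k+1$ in $r^2$, with coefficients $O(n^{2k+7})$. Since every $\beta_l$ is nonzero, matching its nonconstant coefficients prescribes $\mathsf M_1,\dots,\mathsf M_{k+1}$, each of size $O(n^{2k+7})$. This is a Vandermonde system for the $a_j$, and Cramer's rule gives $|a_j|\le P$. Choose $\Omega_0$ to match the constant terms.

The sequence $\mathsf M_l$ obeys the linear recurrence with characteristic polynomial $\prod_j(x-x_j)$. The non-leading coefficients of this polynomial are $O(R^{-2})$. Therefore
\[
|\mathsf M_l|\le Cn^{2k+7}(CR^{-2})^{\lfloor(l-1)/(k+1)\rfloor}\qquad(l\ge1).
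\]
The terms with $l>k+1$ thus contribute $O(n^{2k+7}R^{-2})=O(n^{7-4k})$ in $C^2(B_3)$. For $k\ge9$ and large $n$, this is at most $n^{-3k}$.
\end{proof}

\end{document}
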